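\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\WW}{\mathcal W}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\SSS}{\mathcal S}
\newcommand{\ecc}{\mathbf e}
\newcommand{\im}{\mathrm i}
\newcommand{\nn}{\mathsf n}
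\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Stochastic diffusion of Lebesgue typical asteroids\\
in the planar 3-body problem with a very eccentric Jupiter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chirikov predicted that the actions of a chaotic Hamiltonian system evolve like a
diffusion process. For the eccentricity of an asteroid, this has been established
only for special sets of initial conditions, of zero Lebesgue measure. We prove it
for Lebesgue measure itself, in the restricted planar elliptic 3-body problem in
which Jupiter has a small mass $\mu$ and an eccentricity $e_0$ close to one. For
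every absolutely continuous distribution of asteroids, the semimajor axis and the
proper eccentricity, observed during $\mu^{-2}$ revolutions of Jupiter, converge to
a nondegenerate two dimensional diffusion with explicit coefficients. In the inner
belt the condition $1-e_0\le\mu^7$ suffices. There, any prescribed itinerary, for
instance from almost circular to almost radial orbits, is followed by a proportion
of the asteroids which stays bounded below as $\mu\to0$. The same limit holds in
the full planar 3-body problem. No numerical hypothesis is used.

\smallskip
There are four steps.

1. \emph{(Flyby map)} One revolution of Jupiter is a smooth kick of size $\mu$
composed with a very strong shear.

2. \emph{(Standard pairs)} Outside a set of measure $o(\mu^2)$, the shear makes the
phase of the next kick almost uniform, given the past.

3. \emph{(Martingale analysis)} Averaging over the secular precession yields a
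generator in divergence form.

4. \emph{(Nondegeneracy)} An asymptotic formula for the exponentially small first
harmonic of the kick shows that this generator is elliptic.
\end{abstract}

\tableofcontents

\section{Introduction}

Are planetary systems stable? For the Newtonian $N$-body problem there are two
kinds of rigorous answers. KAM theory gives quasiperiodic motions filling sets of
positive measure \cite{Arn63,Fej02}. The theory of Arnold diffusion \cite{Arn64}
gives orbits whose elliptic elements drift, see \cite{FGKR,DKRS,CFG,CG25}. These
unstable orbits are obtained by shadowing invariant objects, and the constructions
give no lower bound for their measure which survives as the small parameter tends
to zero. Chirikov \cite{Chi79} proposed a statistical description of instability:
in a chaotic region, the actions of a \emph{typical} orbit should behave like a
diffusion process.

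\subsection{The asteroid belt and the conjecture of mixed behavior}

The standard model for an asteroid is the restricted planar elliptic 3-body problem
(RPE3BP), in which a massless body is attracted by the Sun and Jupiter. Guardia,
Kaloshin, Mart\'in and Roldan \cite{GKMR} study it at the $3:1$ resonance, as the
eccentricity $e_0$ of Jupiter tends to zero. Under two Ans\"atze, checked
numerically in \cite{GKMR2}, they prove that the suitably corrected eccentricity of
the asteroid converges to an It\^o process. The randomness comes from a Bernoulli
measure on a normally hyperbolic lamination, as in \cite{KZZ,CGK}, so the orbits
they describe have zero Lebesgue measure. They conjecture that the belt contains,
besides the KAM tori, a set which is \emph{not small} and on which the eccentricity
diffuses.

We prove that such diffusion takes place in the RPE3BP at the other end of the
range of $e_0$. It takes place for asymptotically all initial conditions in an open
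region which does not depend on the parameters. The conjecture for small $e_0$ is
not settled here.

\subsection{The Chirikov mechanism}

When $e_0$ is close to one, Jupiter acts on the asteroid through short kicks, of
the size of its mass $\mu$, separated by its long period $P$. A kick changes the
mean motion of the asteroid by $\OO(\mu)$, and therefore changes its phase at the
next kick by $\OO(\mu P)$. If $\mu P\gg1$, the mean motion resonances overlap
\cite{Chi79,Wis80} and one expects the successive phases to be almost independent.

This heuristic is well known in astronomy. It underlies the Kepler map for comets
\cite{Pet86,CV89}, the random walk model of Mushkin and Katz for eccentric triples
\cite{MK20}, which includes an average over the secular motion, and the map of
\cite{Cas25} for a planet with an eccentric companion. The energy exchanged in one
distant passage was computed in a multipole approximation in \cite{Heg75,RH03}. On
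the mathematical side, the closest result is that of Blumenthal, De Simoi and Zhang
\cite{BDZ}. They prove a central limit theorem, with Lebesgue initial data, for a
slow--fast standard map with a large parameter.

\subsection{The restricted planar elliptic 3-body problem}

Identify the plane with $\CC$. The Sun has mass $1$ and Jupiter has mass $\mu$. In
heliocentric coordinates the asteroid has Hamiltonian
\begin{equation}\label{eq:RPE}
\frac{|p|^2}{2}-\frac1{|q|}+\mu\,U(q,Q(t)),\qquad
U(q,Q)=\frac1{|Q|}+\frac{\langle q,Q\rangle}{|Q|^3}-\frac1{|Q-q|}.
\end{equation}
Jupiter moves counterclockwise on a Kepler ellipse $Q(t)$ of eccentricity $e_0$,
with perihelion $Q(0)=1$. Its semimajor axis is $a_0=(1-e_0)^{-1}$ and its period is
\begin{equation}\label{eq:period}
P=2\pi a_0^{3/2}(1+\mu)^{-1/2}.
\end{equation}
As $\mu\to0$ and $e_0\to1$, this motion tends to the parabolic motion
\[
Q_*(t)=(1+\im\tau)^2,\qquad t=\sqrt2\,(\tau+\tau^3/3).
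\]
We use the Delaunay coordinates $(\ell,L,g,G)$, write $y=(L,G,g)$, and put
$\TT=\RR/2\pi\ZZ$. The asteroid has semimajor axis $a=L^2$, eccentricity
$\ecc=\sqrt{1-G^2/L^2}$ and position
\[
q(\ell,y)=a\,e^{\im g}\bigl(\cos u-\ecc+\im\sqrt{1-\ecc^2}\,\sin u\bigr),
\qquad \ell=u-\ecc\sin u .
\]
The \emph{belt} $\YY$ is the set of $y$ with $0<G<L$ whose ellipse lies in the open
convex region bounded by the parabola. On $\TT\times\YY$ we define the \emph{kick
potential} and its average,
\begin{equation}\label{eq:F}
F(\ell,y)=\int_{\RR}U\bigl(q(\ell+L^{-3}t,y),Q_*(t)\bigr)\,dt,\qquad
\ol F(y)=\frac1{2\pi}\int_\TT F(\ell,y)\,d\ell .
\end{equation}
They contain no parameter, and they are analytic (Lemma \ref{lem:analytic}).

\subsection{Diffusion processes on the space of secular tori}

The function $\ol F$ is the secular Hamiltonian. It has one degree of freedom
$(g,G)$ and depends on $L$ as a parameter. An open set $\WW\subset\YY$ is an
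\emph{action-angle domain} if $\TT\times\WW$ carries analytic symplectic
coordinates $(\varphi,I)\in\TT^2\times\II$, with $\II\subset\RR^2$ open and
connected, such that
\[
I=(L,J(y)),\qquad\varphi=(\ell+\chi(y),\psi(y)),\qquad
\ol F=\ol F(I),\qquad \pa_J\ol F\ne0 .
\]
Every nonconstant periodic orbit of $\ol F$ has such a neighborhood. On $\II$ we
define the matrix $D\ge0$ and the operator $\LL$ by
\begin{equation}\label{eq:D}
D_{ij}(I)=\frac1{(2\pi)^2}\int_{\TT^2}\pa_{\varphi_i}F\,\pa_{\varphi_j}F\,d\varphi,
\qquad
\LL=\frac12\sum_{i,j=1}^2\pa_{I_i}\bigl(D_{ij}\,\pa_{I_j}\bigr).
\end{equation}
Thus $\LL$ generates the It\^o diffusion
\begin{equation}\label{eq:SDE}
dX_s=b(X_s)\,ds+D(X_s)^{1/2}\,dB_s,\qquad b_i=\frac12\sum_j\pa_{I_j}D_{ij}.
\end{equation}
We call a domain $\Omega\Subset\II$ \emph{admissible} if its boundary is smooth and
$D$ is positive definite on $\ol\Omega$.

Let $\nu$ be an absolutely continuous probability measure on
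$\TT\times I^{-1}(\Omega)$, independent of $\mu$ and $e_0$. Choose $(\ell,y)$ with
law $\nu$ at the aphelion time $t=-P/2$, and let it evolve under \eqref{eq:RPE}.
Define
\[
X^\mu_s=\text{the value of $I(y)$ after $s\mu^{-2}$ revolutions of Jupiter,}
\]
stopped when it first reaches $\pa\Omega$.

\begin{definition}\label{def:limit}
The \emph{diffusion limit holds on $\Omega$ with exponent $A$} if the following is
true for every such $\nu$. As $\mu\to0$, with any $a_0=a_0(\mu)\ge\mu^{-A}$, the
process $X^\mu$ converges in law in $C([0,\infty),\RR^2)$ to the solution of
\eqref{eq:SDE} with initial law $I_*\nu$, stopped at $\pa\Omega$.
\end{definition}

\subsection{Stochastic diffusion for Lebesgue measure: main results}

In the inner part of the belt the secular orbits are graphs over $g$. We take
$J=\frac1{2\pi}\oint G\,dg$ and call $\ecc_p=\sqrt{1-J^2/L^2}$ the \emph{proper
eccentricity}. The pair $(a,\ecc_p)$ is a smooth reparameterization of $I$.

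\begin{theorem}\label{thm:inner}
For every $\delta\in(0,1/2)$ there is $a_\delta>0$ such that
\[
\II_\delta=\{0<a<a_\delta,\ \delta<\ecc_p<1-\delta\}
\]
is the set of actions of an action-angle domain, on which $\ecc=\ecc_p+\OO(a)$. The
matrix $D$ is positive definite at every point of $\II_\delta$. On every smooth
domain $\Omega\Subset\II_\delta$ the diffusion limit holds with exponent $7$, that
is, whenever $0<1-e_0\le\mu^7$.
\end{theorem}

The phenomenon is not confined to small semimajor axes.

\begin{theorem}\label{thm:belt}
In every action-angle domain of the belt, $D$ is positive definite outside a proper
analytic subset of $\II$. On every admissible $\Omega$ the diffusion limit holds
with some finite exponent $A=A(\Omega)$.
\end{theorem}

\begin{corollary}\label{cor:instability}
In the setting of either theorem the following holds.
\begin{enumerate}
\item Let $c:[0,s_0]\to\Omega$ be a continuous path, and let $\epsilon>0$ be smaller
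than its distance to $\pa\Omega$. If $\nu\{|I-c(0)|<\epsilon\}>0$, then
\[
\liminf_{\mu\to0}\ \nu\Bigl\{\sup_{s\le s_0}|X^\mu_s-c(s)|<\epsilon\Bigr\}>0 .
\]
\item There are $C,c'>0$ such that, for all $s$,
\[
\limsup_{\mu\to0}\ \nu\{I\in\Omega\text{ during $s\mu^{-2}$ revolutions}\}
\le Ce^{-c's}.
\]
In particular, the measure of the set of orbits which remain in $I^{-1}(\Omega)$
forever tends to zero.
\end{enumerate}
\end{corollary}

For example, take $\delta=10^{-3}$. A proportion of the asteroids of the inner belt
which is bounded below as $\mu\to0$ goes from $\ecc<0.01$ to $\ecc>0.99$. Meanwhile
their semimajor axis can be kept almost constant, or divided by any given factor.

We now give the asteroid a mass. Consider the planar 3-body problem with masses
$1-\sigma$, $\sigma$, $\mu$, where $0<\sigma\le1/2$. Let $q$ and $Q$ be the inner
and outer Jacobi vectors. Let $(\ell,y)$ be the elements of the inner ellipse, with
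$g$ measured from the perihelion of Jupiter. Let $a_2$ and $\ell_2$ be the semimajor
axis and the mean anomaly of Jupiter. By a choice of the unit of length, we fix the
total angular momentum to be $\sqrt2\mu/(1+\mu)$. We write the total energy as
$-\mu/(2a_0)$, which now defines $a_0$, and we put
\[
\beta=\sigma(1-\sigma)\,a_0/\mu .
\]
On this level we start at $\ell_2=-\pi$, with $(\ell,y)$ of law $\nu$. We count the
revolutions of Jupiter by $\ell_2$, and define $X^\mu$ as before.

\begin{theorem}\label{thm:full}
Fix $0<\beta_0<\inf_\Omega L^2$. Theorems \ref{thm:inner} and \ref{thm:belt} and
Corollary \ref{cor:instability} hold for the full planar 3-body problem, with the
same limit process and the same exponents, for any choice of $\sigma$ such that
$\beta\le\beta_0$. Until the stopping time,
\[
a_0/a_2=1-\beta/a+\OO(\mu).
\]
\end{theorem}

If $\beta$ stays away from zero, both semimajor axes therefore undergo random
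relative changes of order one. For fixed masses with
$\sigma\le\beta_0\mu^{A+1}/2$ the allowed values of $a_0$ fill an interval. Letting
the energy, the scale, the orientation and the initial time vary, the initial
conditions covered by Theorem \ref{thm:full} fill a set of positive measure in the
whole phase space.

\begin{remark}[Comparison with earlier limit theorems]
In \cite{GKMR} the initial measures are singular and the limit is one dimensional.
Capi\'nski and Gidea \cite{CG23} obtain a Brownian motion with drift for the energy
in the RPE3BP, on selected sets whose measure tends to zero. Marco and Sauzin
\cite{MS04} obtain random walks in specially constructed Gevrey Hamiltonians. Here
$\nu$ is arbitrary and fixed, both actions diffuse, and all nondegeneracy conditions
are proved. On the other hand, \cite{GKMR,CG23} allow realistic mass ratios and an
almost circular perturber, which we do not.
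\end{remark}

\begin{remark}
The exponent $7$ is not expected to be optimal. The heuristic threshold
$\mu P\sim1$ for resonance overlap corresponds to $1-e_0\sim\mu^{2/3}$. We prove
nothing about ergodicity or Lyapunov exponents over infinite times.
\end{remark}

\subsection{Plan of the proof}

We say that $F$ is \emph{of type $r$} on $\KK\subset\YY$ if, at each point of
$\TT\times\KK$, some partial derivative of $\pa_\ell^2F$ of order between $0$ and
$r$ does not vanish. Our results follow from two propositions and the formula for
$a_2$, which is \eqref{eq:energy} below.

\begin{proposition}\label{prop:limit}
Let $\Omega$ be admissible and let $F$ be of type $r\ge2$ on $I^{-1}(\ol\Omega)$.
Then the diffusion limit holds on $\Omega$ with exponent $3r+1$, both in the
restricted problem and in the full problem with $\beta\le\beta_0$. The exit time
from $\Omega$ also converges in law.
\end{proposition}

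\begin{proposition}\label{prop:nondeg}
\begin{enumerate}
\item For small $a_\delta$, the set $\II_\delta$ corresponds to an action-angle
domain on which $\ecc=\ecc_p+\OO(a)$, $D$ is positive definite, and $F$ is of
type $2$.
\item $F$ is of finite type on every compact subset of $\YY$, and
$\det D\not\equiv0$ in every action-angle domain.
\end{enumerate}
\end{proposition}

The scheme is as follows.
\begin{enumerate}
\item In Section \ref{sec:coord} we use the mean anomaly of Jupiter as time. Both
problems then take the same form.
\item In Section \ref{sec:flyby} we average over $\ell$ to high order while Jupiter
is far away. This gives estimates for the kick which are uniform in $P$. We then
compute the generator which would result from independent uniform phases.
\item In Section \ref{sec:pairs} we justify this computation and prove Proposition
\ref{prop:limit}. We use the method of standard pairs and martingale problems of
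Dolgopyat \cite{Dol05}, and we remove a critical set as in \cite{BDZ}.
\item In Section \ref{sec:nondeg} we prove Proposition \ref{prop:nondeg}. No
truncation of the multipole expansion captures the size of the first harmonic of
$F$, so we sum it by contour integration.
\end{enumerate}

\section{Delaunay coordinates and a change of time}\label{sec:coord}

In Sections \ref{sec:coord}--\ref{sec:pairs} we assume the hypotheses of Proposition
\ref{prop:limit}. Choose a domain $\Omega'$ with $\Omega\Subset\Omega'\Subset\II$
and a compact neighborhood $\KK\subset\WW$ of $I^{-1}(\ol{\Omega'})$. We take them
so small that, on $\KK$, the matrix $D$ is positive definite, $F$ is of type $r$,
and $L^2>\beta_0$. Near-identity changes of variables shrink $\KK$ by $\OO(\mu)$,
which is harmless if one starts from a slightly larger set.

We always have $\mu\to0$ and $a_0\ge\mu^{-(3r+1)}$, and $P$ is given by
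\eqref{eq:period}. We put $M=1+\mu$, and $\beta=0$ in the restricted problem. All
constants and all $o(1)$ terms are uniform in $a_0$ and $\beta$.

Let $\langle t\rangle=1+\dist(t,P\ZZ)$. We denote by $\SSS^m$ the class of smooth
functions $R(\ell,y,t)$, $P$-periodic in $t$ and depending on the parameters, such
that
\[
|\pa_{\ell,y}^\alpha\pa_t^jR|\le C_{\alpha j}\langle t\rangle^{-m-j}
\quad\text{on }\TT\times\KK\times\RR,\quad\text{for all }\alpha,j .
\]

\begin{lemma}\label{lem:kepler}
Let $\hat Q(t;a_0,p)$ be the counterclockwise solution of $\ddot Q=-Q/|Q|^3$ with
semimajor axis $a_0$ and semi-latus rectum $p$, whose perihelion is reached at $t=0$
on the positive real axis. For $p$ in a compact subset of $(0,\infty)$, large $a_0$
and $|t|\le\pi a_0^{3/2}$,
\[
|\hat Q|\ge c(1+|t|)^{2/3},\qquad
|\pa_t^j\pa_p^m\hat Q|\le C_{jm}(1+|t|)^{2/3-j}.
\]
As $a_0\to\infty$, $\hat Q$ tends to the parabolic motion with the same $p$, locally
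uniformly in $t$.
\end{lemma}

\begin{proof}
Put $\epsilon=\sqrt{1-p/a_0}$ and $d=p/(1+\epsilon)$. Let $w/\sqrt{a_0}$ be the
eccentric anomaly, and define $S_1=\sqrt{a_0}\sin(w/\sqrt{a_0})$,
$S_2=\int_0^wS_1$ and $S_3=\int_0^wS_2$. Kepler's formulas read
\[
\hat Q=d-S_2+\im\sqrt p\,S_1,\qquad t=d\,w+\epsilon S_3,\qquad
|\hat Q|=\pa_wt=d+\epsilon S_2 .
\]
For $|w|\le\pi\sqrt{a_0}$ we have $|\pa_w^jS_i|\le C(1+|w|)^{i-j}$ and
$S_2\ge2w^2/\pi^2$. Hence $|\hat Q|\asymp(1+|w|)^2$ and $1+|t|\asymp(1+|w|)^3$. The
operator $\pa_t=|\hat Q|^{-1}\pa_w$ lowers the order of growth in $w$ by three. The
derivative in $p$ at fixed $t$, which is $\pa_p-(\pa_pt)|\hat Q|^{-1}\pa_w$, does
not raise it. This gives the estimates. The last claim follows from
$S_i\to w^i/i!$.
\end{proof}

\begin{proposition}\label{prop:model}
Use $t=P\ell_2/2\pi$ as time. In both problems, as long as $y\in\KK$, the variables
$(\ell,y)$ evolve under a Hamiltonian
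\begin{equation}\label{eq:model}
h(L)+\mu R(\ell,y,t),\qquad \omega(L):=h'(L)=(L^2-\beta)^{-3/2},\qquad R\in\SSS^2 .
\end{equation}
Moreover, uniformly on $\TT\times\KK$,
\begin{equation}\label{eq:Rlimit}
\int_{-P/2}^{P/2}R(\theta+\omega(L)t,y,t)\,dt\longrightarrow F(\theta,y).
\end{equation}
\end{proposition}

\begin{proof}
If $q$ is bounded and $Q$ stays away from $q$ and from $0$, then
\begin{equation}\label{eq:Ubound}
|\pa_q^\alpha\pa_Q^\gamma U|\le C_{\alpha\gamma}|Q|^{-3-|\gamma|},
\end{equation}
because the monopole and dipole terms cancel in \eqref{eq:RPE}. In the restricted
problem, $R=U(q(\ell,y),\hat Q(\sqrt Mt;a_0,1+e_0))$. By Lemma \ref{lem:kepler},
Jupiter stays at a definite distance from the ellipses of $\KK$, and $R\in\SSS^2$.
Dominated convergence gives \eqref{eq:Rlimit}.

In the full problem put $\mu_1=\sigma(1-\sigma)$ and $\mu_2=\mu/M$. Note that
$\mu_1=\beta\mu/a_0\to0$. The Hamiltonian in Jacobi coordinates is
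\[
-\frac{\mu_1}{2L^2}-\frac{\mu}{2a_2}+\mu\mu_1U_\sigma(q,Q),\qquad
U_\sigma=\frac{U((1-\sigma)q,Q)}{1-\sigma}+\frac{U(-\sigma q,Q)}{\sigma}.
\]
Since $U$ vanishes to second order at $q=0$, the function $U_\sigma$ satisfies
\eqref{eq:Ubound} uniformly and tends to $U$. The action form is
\[
\mu_1(L\,d\ell+G\,dg_1)+\mu_2(L_2\,d\ell_2+G_2\,dg_2),\qquad
L_2=\sqrt{Ma_2},\quad g=g_1-g_2 .
\]
Conservation of angular momentum gives $G_2=\sqrt2-\beta MG/a_0$. Put
$\Lambda=\sqrt{a_2/a_0}$. In the frame attached to the perihelion of Jupiter, the
scaling of the Kepler problem gives
\[
Q=\Lambda^2\hat Q(\sqrt Mt;a_0,p/\Lambda^2),\qquad p=G_2^2/M\to2 .
\]
So $U_\sigma(q,Q)$ is a function $\tilde U(\ell,y,t;\Lambda)$. It belongs to
$\SSS^2$, together with its $\Lambda$-derivatives, for $\Lambda$ in any compact
subset of $(0,\infty)$. Conservation of energy reads
\begin{equation}\label{eq:energy}
\Lambda^{-2}=\Lambda_0^{-2}+2\beta\mu\,\tilde U,\qquad
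\Lambda_0=(1-\beta/L^2)^{-1/2}.
\end{equation}
Writing $\Lambda=\Lambda_0-\beta\mu R$, this becomes
\[
R=\tilde U\int_0^1(\Lambda_0^{-2}+2\beta\mu x\tilde U)^{-3/2}\,dx,\qquad
\tilde U=\tilde U(\ell,y,t;\Lambda_0-\beta\mu R).
\]
For small $\mu$ the right hand side is a contraction in $R$. Differentiating the
fixed point equation, we get $R\in\SSS^2$ and
$R=\Lambda_0^3\,\tilde U(\ell,y,t;\Lambda_0)+\OO(\mu\langle t\rangle^{-2})$. For the
same reason the Hamiltonian has positive derivative in $L_2$, so $\ell_2$ increases
along orbits.

On the level set, the action form divided by $\mu_1$ equals
$L\,d\ell+G\,dg+\beta^{-1}\Lambda\,dt$ up to a closed form. By the
Poincar\'e--Cartan reduction, the motion is governed by the Hamiltonian
$(1-\Lambda)/\beta=h+\mu R$, where $h=(1-\Lambda_0)/\beta$ and
$h'=\Lambda_0^3L^{-3}=(L^2-\beta)^{-3/2}$.

To prove \eqref{eq:Rlimit} we may assume that $\beta$ converges. Then
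$Q\to Q_*(\Lambda_0^3t)$, and the integral tends to
\[
\int_\RR\Lambda_0^3\,U\bigl(q(\theta+L^{-3}\Lambda_0^3t,y),Q_*(\Lambda_0^3t)\bigr)\,dt
=F(\theta,y).\qedhere
\]
\end{proof}

From now on we only deal with \eqref{eq:model}. Note that $\omega$ and $\omega'$ are
bounded away from zero on $\KK$. Our sign convention is $\dot f=\{f,H\}$.

\section{The flyby map}\label{sec:flyby}

\subsection{A kick and a shear}

Let $\Phi^x(\ell,y)=(\ell+xP\omega(L),y)$ be the unperturbed flow during $x$
revolutions. Fix a large integer $k$; the value $k=r+20$ is more than enough.

\begin{proposition}\label{prop:flyby}
There is a $P$-periodic symplectic change of variables
$\Psi_t=\mathrm{Id}+\OO_{C^k}(\mu)$ after which the map from $t=-P/2$ to $t=P/2$
equals $\Phi^{1/2}\circ S\circ\Phi^{1/2}$. Here $S$ is the map from $t=-P/2$ to
$t=P/2$ of a Hamiltonian $\mu V_t(\theta,y)$ such that
\[
\|V_t\|_{C^k}\le C\langle t\rangle^{-2},\qquad
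F_\mu:=\int_{-P/2}^{P/2}V_t\,dt\longrightarrow F\quad\text{in }C^{k-1}.
\]
During one revolution $y$ varies by $\OO(\mu)$.
\end{proposition}

\begin{proof}
Suppose that the Hamiltonian is $h+\mu N+\mu Z$, where $N\in\SSS^2$ does not depend
on $\ell$, and $Z\in\SSS^m$, $m\ge2$, has zero mean in $\ell$. This holds initially
with $m=2$. Let $\Gamma\in\SSS^m$ be the zero mean solution of
$\omega\,\pa_\ell\Gamma=Z$. Apply, for each $t$, the time one map of the Hamiltonian
$\mu\Gamma(\cdot,t)$. This map differs from the identity by an element of
$\mu\SSS^m$, so composition with it preserves our classes. By Taylor's formula the
new Hamiltonian is $h+\mu N+\mu Z'$, where
\[
Z'+\pa_t\Gamma\in\mu\SSS^{m+2}.
\]
Indeed, the term $\mu\{h,\Gamma\}=-\mu Z$ cancels $\mu Z$, and every term of order
$\mu^2$ contains a bracket of $\Gamma$ with an element of $\SSS^2$. Thus
$Z'\in\SSS^{m+1}$. We move its mean into $N$ and repeat. Since
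$Z-Z'=(\omega\pa_\ell+\pa_t)\Gamma+\OO(\mu\langle t\rangle^{-2})$, each step changes
the integral in \eqref{eq:Rlimit} by $\OO(P^{-2}+\mu)$.

After $k$ steps, $Z\in\SSS^{k+2}$. The symplectic substitution
$\ell=\theta+\omega(L)t$, $|t|\le P/2$, removes $h$ and leaves the Hamiltonian
$\mu V_t$ with
\[
V_t(\theta,y)=N(y,t)+Z(\theta+\omega(L)t,y,t).
\]
Each derivative of the second term costs at most a factor $\langle t\rangle$. Hence
$\|V_t\|_{C^k}\le C\langle t\rangle^{-2}$. It follows that $F_\mu$ is bounded in
$C^k$. It converges uniformly to $F$, and therefore also in $C^{k-1}$. The remaining
claims are now immediate.
\end{proof}

As $\int\|V_t\|_{C^k}dt$ is bounded, Gronwall's inequality gives
\begin{equation}\label{eq:S}
S(\theta,y)=\bigl(\theta+\mu B_\theta,\ y+\mu B_y\bigr),\qquad
\|B\|_{C^{k-1}}\le C,\qquad B_L\to-\pa_\theta F\ \text{ in }C^{k-2},
\end{equation}
where $B_L$ is the $L$-component of $B_y$. Integrating $\dot f=\mu\{f,V_t\}$ twice
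gives
\begin{equation}\label{eq:dyson}
f\circ S=f+\mu\{f,F_\mu\}+\mu^2\iint_{t'<t}\{\{f,V_t\},V_{t'}\}\,dt'dt
+\OO(\mu^3\|f\|_{C^3}).
\end{equation}

\subsection{The generator for uniform phases}

For a function $f(y)$, let
\[
(\Pi f)(y)=\frac1{2\pi}\int_\TT f\bigl(y+\mu B_y(\theta,y)\bigr)\,d\theta .
\]
Let $\ol F_\mu$ be the $\theta$-average of $F_\mu$. Since $\ol F_\mu\to\ol F$ and
$\pa_J\ol F\neq0$, the level curves of $\ol F_\mu$ are graphs over $\psi$. The usual
generating function then gives action-angle coordinates $(\varphi^\mu,I^\mu)$ for
$\ol F_\mu$ near $\TT\times I^{-1}(\ol{\Omega'})$. They have the same form as
$(\varphi,I)$ and converge to them in $C^{k-3}$.

The next lemma removes the secular precession by a corrector, as is customary in
stochastic averaging \cite{FW}.

\begin{lemma}\label{lem:generator}
For every smooth $f:\RR^2\to\RR$ there are functions $f_\mu(y)$, bounded in $C^1$,
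such that uniformly near $I^{-1}(\ol{\Omega'})$
\[
f_\mu=f\circ I^\mu+\OO(\mu),\qquad
\Pi f_\mu-f_\mu=\mu^2(\LL f)\circ I^\mu+o(\mu^2).
\]
\end{lemma}

\begin{proof}
Work in the coordinates $(\varphi^\mu,I^\mu)$ and drop the superscript. If $u$
depends only on $y$, the $\theta$-average of $\{u,F_\mu\}$ is
$\{u,\ol F_\mu\}=\pa_J\ol F_\mu\,\pa_\psi u$. So \eqref{eq:dyson} gives
$\Pi f-f=\mu^2v+\OO(\mu^3)$ for $f=f(I)$, where $v(I,\psi)$ is the $\theta$-average
of the double integral.

Denote the average over $\varphi\in\TT^2$ by $[\,\cdot\,]$. Integration by parts
gives $[\{u,u'\}]=-\sum_j\pa_{I_j}[u\,\pa_{\varphi_j}u']$ for any functions $u,u'$.
As $\{f,V_t\}=-\sum_i\pa_{I_i}f\,\pa_{\varphi_i}V_t$, we obtain
\[
\bigl[\{\{f,V_t\},V_{t'}\}\bigr]=\sum_{i,j}\pa_{I_j}
\Bigl(\bigl[\pa_{\varphi_i}V_t\,\pa_{\varphi_j}V_{t'}\bigr]\,\pa_{I_i}f\Bigr).
\]
The average on the right equals $-[V_t\,\pa_{\varphi_i}\pa_{\varphi_j}V_{t'}]$, which
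is symmetric in $t$ and $t'$. Its integral over $t'<t$ is therefore
$\frac12[\pa_{\varphi_i}F_\mu\,\pa_{\varphi_j}F_\mu]$, and this tends to
$\frac12D_{ij}$ in $C^1$. Hence $[v]=\LL f+o(1)$.

Let $w(I,\psi)$ be the zero mean solution of $\pa_J\ol F_\mu\,\pa_\psi w=[v]-v$. It
is bounded in $C^3$, so $\Pi w-w=\mu([v]-v)+\OO(\mu^2)$. The function
$f_\mu=f+\mu w$ has the required properties.
\end{proof}

\section{Dynamics on standard curves}\label{sec:pairs}

Take the state at the $n$-th aphelion passage, in the coordinates of Proposition
\ref{prop:flyby}, and let $z_n=(\theta_n,y_n)$ be its image under $\Phi^{1/2}$. Then
\[
z_{n+1}=\PP(z_n),\qquad\PP=\Phi^1\circ S .
\]
The map $\PP$ is injective and preserves Lebesgue measure. Put
\[
K=\mu P,\qquad\eta=\mu^{2r+1/8}.
\]
Since $P\ge a_0^{3/2}\ge\mu^{-(9r+3)/2}$ and $r\ge2$, we have
\begin{equation}\label{eq:Keta}
K\eta^2\ge\mu^{-r/2-1/4}\ge\mu^{-5/4}.
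\end{equation}

\subsection{The critical set}

The map $\PP$ expands in the $\theta$ direction except near the zeros of
$\xi=\pa_\theta B_L$. Define
\[
\mathcal Z=\bigl\{(\theta,y)\in\TT\times\KK:\ |\xi(\theta,y)|<2\eta\ \text{ or }\
\dist(\theta,2\pi\ZZ)<\mu^3\bigr\}.
\]

\begin{lemma}\label{lem:critical}
$\Leb(\mathcal Z)\le C\mu^{2+1/(8r)}$.
\end{lemma}

\begin{proof}
By the type condition and polarization, every point of $\TT\times\KK$ has a
neighborhood on which $|\pa_v^j\pa_\theta^2F|\ge2c>0$, for some direction $v$ and
some $j\le r$. By \eqref{eq:S}, $|\pa_v^j\xi|\ge c$ there for small $\mu$. If $j=0$,
the neighborhood does not meet $\{|\xi|<2\eta\}$. If $j\ge1$, we use the sublevel
estimate (see \cite{CCW}): if $|f^{(j)}|\ge c$ on an interval, then
$\Leb\{|f|<\epsilon\}\le C_j(\epsilon/c)^{1/j}$. Fubini's theorem and a finite cover
give $\Leb(\mathcal Z)\le C(\eta^{1/r}+\mu^3)$.
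\end{proof}

\subsection{Invariance of standard pairs}

\begin{definition}
A \emph{standard pair} $(\gamma,\rho)$ consists of a $C^2$ map
$\gamma:[0,2\pi]\to\KK$ and a positive $C^1$ probability density $\rho$ on
$[0,2\pi]$ such that
\[
|\gamma'|\le\mu^2\eta,\qquad|\gamma''|\le\mu,\qquad|\rho'|\le\mu^{9/8}\rho .
\]
We identify it with the measure $\rho\,d\theta$ on the graph
$\{(\theta,\gamma(\theta))\}$.
\end{definition}

\begin{lemma}\label{lem:pairs}
Let $(\gamma,\rho)$ be a standard pair with $I^\mu(\gamma(0))\in\Omega'$. There are
finitely many intervals in $[0,2\pi]$, with disjoint interiors, such that:
\begin{enumerate}
\item $\PP$ sends the normalized restriction of $(\gamma,\rho)$ to each of them to a
standard pair;
\item the graph of $\gamma$ over the complement of their union lies in $\mathcal Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\PP(\theta,\gamma(\theta))=(\Theta(\theta),Y(\theta))$ with $\Theta$ real
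valued, so that
\[
Y=\gamma+\mu B_y,\qquad\Theta=\theta+\mu B_\theta+P\omega(Y_L).
\]
We have $|Y'|+|Y''|\le C\mu$ and $Y_L'=\mu(\xi+\OO(\mu\eta))$. Hence
\[
\Theta'=K\omega'(Y_L)\bigl(\xi+\OO(\mu\eta)\bigr)+\OO(1),\qquad|\Theta''|\le CK .
\]
By \eqref{eq:Keta}, $|\Theta'|\ge cK\eta$ wherever $|\xi|\ge\eta$. Select all the
intervals on which $|\xi|\ge\eta$ and which $\Theta$ maps onto some
$[2\pi j,2\pi(j+1)]$. Their interiors are disjoint, because $\Theta$ is monotone on
each component of $\{|\xi|\ge\eta\}$. Their lengths are at least $c/K$, so there are
finitely many.

On a selected interval, the image pair $(\tilde\gamma,\tilde\rho)$ is given by
$\tilde\gamma\circ\Theta=Y$ and
$\tilde\rho\circ\Theta=\mathrm{const}\cdot\rho/|\Theta'|$. By \eqref{eq:Keta},
\begin{align*}
|\tilde\gamma'|&\le\frac{|Y'|}{|\Theta'|}\le\frac{C\mu}{K\eta}\le C\mu^{9/4}\eta,\\
|\tilde\gamma''|&\le\frac{|Y''|}{|\Theta'|^2}+\frac{|Y'\Theta''|}{|\Theta'|^3}
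\le\frac{C\mu}{K^2\eta^3}\le C\mu^{7/2}\eta,\\
\frac{|\tilde\rho'|}{\tilde\rho}&\le\frac{|\rho'/\rho|}{|\Theta'|}
+\frac{|\Theta''|}{|\Theta'|^2}\le\frac C{K\eta^2}\le C\mu^{5/4}.
\end{align*}
Thus the image pair is standard for small $\mu$.

Finally, suppose that $(\theta_0,\gamma(\theta_0))\notin\mathcal Z$. Since $\xi$ is
uniformly Lipschitz and $\eta\ll\mu^3$, the interval
$[\theta_0-c\eta,\theta_0+c\eta]$ lies in $[0,2\pi]$, and $|\xi|\ge\eta$ on it. The
image of each of its halves has length at least $c'K\eta^2>2\pi$. So $\theta_0$
belongs to a selected interval.
\end{proof}

\subsection{The martingale analysis}

\emph{The initial measure.} The law of $X^\mu$ and the law of its claimed limit are
both $1$-Lipschitz functions of $\nu$ in total variation. Also, $\Psi_{-P/2}$
preserves volume and tends to the identity, so it changes any fixed absolutely
continuous measure by $o(1)$ in total variation. We may therefore assume that, in
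the coordinates of Proposition \ref{prop:flyby}, the initial law is a fixed finite
mixture of uniform measures on boxes in $(\ell,L,G,g)$, compactly contained in
$\TT\times I^{-1}(\Omega)$.

Foliate each box by segments in the $L$ direction. On the image of a segment under
$\Phi^{1/2}$ we have $\theta=\ell+P\omega(L)/2$. Hence $dL/d\theta$,
$d^2L/d\theta^2$ and the logarithmic derivative of the density of $\theta$ are all
$\OO(1/P)$, and $1/P\ll\mu^2\eta$. Cut the image at $\theta\in2\pi\ZZ$ and discard
the two end pieces, which have relative mass $\OO(1/P)$. After this negligible
change, the law of $z_0$ is a mixture of standard pairs $(\gamma_0,\rho_0)$, and it
has a density bounded by a constant $C_0$ independent of $\mu$.

\smallskip
\emph{The filtration.} Put $\hat y_0=\gamma_0(0)$. Suppose that $z_n$ has been
assigned a standard pair $(\gamma_n,\rho_n)$, and that $\hat y_n=\gamma_n(0)$
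satisfies $I^\mu(\hat y_n)\in\Omega'$. There are two cases.
\begin{itemize}
\item If $\theta_n$ lies in one of the intervals of Lemma \ref{lem:pairs}, we assign
the image pair to $z_{n+1}$ and put $\hat y_{n+1}=\gamma_{n+1}(0)$.
\item Otherwise $z_n\in\mathcal Z$. We say that the orbit is \emph{lost} at time
$n+1$, and put $\hat y_{n+1}=y_{n+1}$.
\end{itemize}
Let $n_*$ be the first time at which the orbit is lost or
$I^\mu(\hat y_n)\notin\Omega'$. Let $\FF_n$ be generated by the initial pair, the
intervals chosen, and the points $\hat y_j$, up to time $\min(n,n_*)$. On
$\{n<n_*\}$, the conditional law of $z_n$ given $\FF_n$ is $(\gamma_n,\rho_n)$. For
$n\le n_*$ we have $|y_n-\hat y_n|\le2\pi\mu^2\eta$.

Since $\PP$ is injective and preserves volume, Lemma \ref{lem:critical} gives, for
each fixed $s_0$,
\begin{equation}\label{eq:lost}
\mathrm{Prob}\{\text{lost before time }s_0\mu^{-2}\}
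\le C_0\,s_0\mu^{-2}\Leb(\mathcal Z)\longrightarrow0 .
\end{equation}

\smallskip
\emph{One step.} Let $f_\mu$ be as in Lemma \ref{lem:generator}. On $\{n<n_*\}$,
\begin{multline*}
\E\bigl[f_\mu(\hat y_{n+1})-f_\mu(\hat y_n)\,\big|\,\FF_n\bigr]\\
=\int_0^{2\pi}\Bigl(f_\mu\bigl(\hat y_n+\mu B_y(\theta,\hat y_n)\bigr)
-f_\mu(\hat y_n)\Bigr)\rho_n(\theta)\,d\theta+\OO(\mu^2\eta).
\end{multline*}
The expression in parentheses is $\OO(\mu)$, and
$\rho_n=\frac1{2\pi}+\OO(\mu^{9/8})$. Replacing $\rho_n$ by $\frac1{2\pi}$ thus costs
$\OO(\mu^{17/8})$. By Lemma \ref{lem:generator},
\begin{equation}\label{eq:onestep}
\E\bigl[f_\mu(\hat y_{n+1})-f_\mu(\hat y_n)\,\big|\,\FF_n\bigr]
=\mu^2\LL f(I^\mu(\hat y_n))+o(\mu^2).
\end{equation}

\subsection{End of the proof of Proposition \ref{prop:limit} and of Corollary
\ref{cor:instability}}

Extend $D$ from $\Omega'$ to a smooth, uniformly positive definite matrix on $\RR^2$
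which is constant outside a compact set. Extend $b$ and $\LL$ accordingly. Put
$Y_n=I^\mu(\hat y_n)$ for $n\le n_*$. For $n\ge n_*$ continue by
\[
Y_{n+1}=Y_n+\mu^2b(Y_n)+\mu D(Y_n)^{1/2}\zeta_n,
\]
where the $\zeta_n$ are uniform on $\{\pm1\}^2$ and independent of each other and of
the orbit.

Let $f$ be smooth, with all derivatives of positive order bounded. We use
\eqref{eq:onestep} before $n_*$ and Taylor's formula afterwards. It follows that
\[
f(Y_n)-f(Y_0)-\mu^2\sum_{j<n}\LL f(Y_j)
\]
differs by $\OO(\mu)+n\cdot o(\mu^2)$ from a martingale with increments $\OO(\mu)$.
Take for $f$ the two coordinate functions. Burkholder's inequality and Kolmogorov's
criterion show that the processes $s\mapsto Y_{\lfloor s\mu^{-2}\rfloor}$ are tight
and that their limits are continuous. Taking general $f$, we see that every limit
solves the martingale problem for $\LL$ with initial law $I_*\nu$. This problem has
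a unique solution, since the coefficients are smooth, bounded and uniformly elliptic
\cite{SV79}. So these processes converge in law to the solution $X$ of
\eqref{eq:SDE}.

Fix $s_0$. By \eqref{eq:lost}, we may ignore the orbits lost before time
$s_0\mu^{-2}$. On the others, the value of $I(y)$ after $s\mu^{-2}$ revolutions is
uniformly $o(1)$-close to $Y_{\lfloor s\mu^{-2}\rfloor}$ for
$s\le\min(s_0,\mu^2n_*)$. If $\mu^2n_*<s_0$, then $Y_{n_*}\notin\Omega'$, so $I(y)$
has left $\ol\Omega$ by that time. Now $X$ is uniformly elliptic and $\pa\Omega$ is
smooth. Almost surely, therefore, $X$ reaches $\pa\Omega$ in finite time and leaves
$\ol\Omega$ immediately afterwards. At such a path, the exit time and the stopped
path depend continuously on the path. The continuous mapping theorem proves
Proposition \ref{prop:limit}.

The support of a uniformly elliptic diffusion with smooth coefficients consists of
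all continuous paths with the given starting point \cite{SV72}. Since the tube in
item 1 of Corollary \ref{cor:instability} is an open set of paths, that item follows
from weak convergence. Item 2 follows from the convergence of the exit times,
because the exit time of such a diffusion from a bounded domain has an exponential
tail.\qed

\section{Nondegeneracy of the kick potential}\label{sec:nondeg}

Write $F=\sum_kF_k(y)e^{\im k\ell}$. Put $z=1+\im\tau$, so that $Q_*=z^2$,
$\ol{Q_*}=(2-z)^2$ and $dt=\sqrt2(1+\tau^2)\,d\tau$. Whenever $|q|<|Q_*|$ we have
$U=-W/(1+\tau^2)$, where
\begin{equation}\label{eq:W}
W=\Bigl(1-\frac q{z^2}\Bigr)^{-1/2}\Bigl(1-\frac{\bar q}{(2-z)^2}\Bigr)^{-1/2}
-1-\frac q{2z^2}-\frac{\bar q}{2(2-z)^2}.
\end{equation}
In complex domains, $\bar q$ stands for the holomorphic continuation of the function
$\ol{q(\ell,y)}$.

\begin{lemma}\label{lem:analytic}
The set $\YY$ is connected, and $F$ is analytic on $\TT\times\YY$.
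\end{lemma}

\begin{proof}
Decreasing $a$ at fixed $(\ecc,g)$ preserves $\YY$, and $\YY$ contains the connected
set $\{a<1/2,\ 0<\ecc<1\}$. This gives the first claim.

Fix $y_0\in\YY$. For some $\varrho>0$, the function $U(q(\ell,y),Q_*(t))$ is
holomorphic for $|\Im\ell|\le\varrho$ and complex $y$ near $y_0$, and is
$\OO((1+|t|)^{-2})$. By \eqref{eq:W}, this is true not only for real $t$, but also
holomorphically in $t$ in two sectors $|\Re t|\ge t_0$, $|\Im t|\le c|\Re t|$. Its
Fourier coefficients in $\ell$ satisfy
$|U_k(y,t)|\le Ce^{-\varrho|k|}(1+|t|)^{-2}$, and
\begin{equation}\label{eq:Fk0}
F_k(y)=\int_\RR U_k(y,t)\,e^{\im kL^{-3}t}\,dt .
\end{equation}
For $k>0$, move the two tails of the contour to $\Im t=c(|\Re t|-t_0)$. On the new
contour $\Im(L^{-3}t)\ge-\varrho/2$ for all $y$ in a smaller complex neighborhood,
independent of $k$. So $F_k$ is holomorphic there and $|F_k|\le Ce^{-\varrho k/2}$.
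The case $k<0$ is symmetric, and the case $k=0$ is clear.
\end{proof}

\subsection{The first harmonic}

Put
\[
\nn=\sqrt2\,a^{-3/2},\qquad\la=\sqrt2\,a^{-1/2},\qquad\kappa=-2\ecc\,e^{\im g},
\qquad E=\la^{-3/2}e^{\la\Re\kappa}.
\]

\begin{proposition}\label{prop:harmonic}
As $a\to0$, uniformly for $\delta/2\le\ecc\le1-\delta/2$ and $|\Im g|\le1/\la$, we
have
\begin{equation}\label{eq:higher}
|F_k|+|\pa_gF_k|\le Ce^{-11k\nn/24}\qquad(k\ge1),
\end{equation}
and $F_1=-\sqrt{2a\la}\;e^{-2\nn/3}\,\sF$, where
\begin{equation}\label{eq:first}
\sF=-c_1(\ecc)e^{\im g}
+c_2(\ecc)\,\kappa^{-1/2}e^{-\sqrt2\kappa^{3/2}/3}\,\la^{-3/2}e^{\la\kappa}+o(1+E).
\end{equation}
The functions $c_1,c_2$ are continuous and never vanish, and
$\Re\kappa^{1/2}\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: an integral formula.} Let $\phi(z)=z^2-z^3/3$. Since
$\im(\tau+\tau^3/3)=\phi(z)-2/3$, formula \eqref{eq:Fk0} becomes
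\begin{equation}\label{eq:Fk}
F_k=-\sqrt2\,e^{-2k\nn/3}\,\frac1{2\pi}\int_\TT e^{-\im k\ell}
\int_{\Re z=1}e^{k\nn\phi(z)}\,W\,\frac{dz}{\im}\,d\ell .
\end{equation}
We have
\[
\Re\phi(x+\im v)=x^2-x^3/3-(1-x)v^2,
\]
and $W=\OO(|z|^{-4})$ for $1/2\le\Re z\le1$. So we can move the contour to
$\Re z=1/2$. There $\Re\phi\le5/24$, which gives \eqref{eq:higher}.

On the new contour the exponential has Gaussian decay, so we can integrate the four
terms of \eqref{eq:W} separately. The constant term contributes nothing to $F_1$.
Thus $F_1=-\sqrt2e^{-2\nn/3}(\sM-\sM_1-\sM_2)$, where $\sM$, $\sM_1$ and $\sM_2$
come from the product, from $q/(2z^2)$ and from $\bar q/(2(2-z)^2)$ respectively.

\smallskip
\emph{Step 2: the dipole terms.} Moving the contour to $\Re z=0$ gives
$\sM_2=\OO(a\nn^{-1/2})$. For $\sM_1$ we first integrate by parts:
\[
\int e^{\nn\phi}z^{-2}\,\frac{dz}\im=\nn\int e^{\nn\phi}(2-z)\,\frac{dz}\im
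=2\sqrt{\pi\nn}\,(1+o(1)).
\]
By the classical Bessel expansions of the Kepler motion, the coefficient of
$e^{\im\ell}$ in $q$ is
$ae^{\im g}\bigl(J_1'(\ecc)+\sqrt{1-\ecc^2}\,J_1(\ecc)/\ecc\bigr)$. Therefore
\[
\sM_1=\sqrt{a\la}\,\bigl(c_1e^{\im g}+o(1)\bigr),\qquad
c_1=\sqrt\pi\,\bigl(J_1'(\ecc)+\sqrt{1-\ecc^2}\,J_1(\ecc)/\ecc\bigr)>0 .
\]

\smallskip
\emph{Step 3: flattening the ellipse.} Let $\alpha_\pm=(1\pm\sqrt{1-\ecc^2})/2$, so
that
\[
q=ae^{\im g}(\alpha_+e^{\im u}+\alpha_-e^{-\im u}-\ecc),\qquad
\alpha_+\alpha_-=\ecc^2/4 .
\]
In $\sM$ use $u$ as the variable of integration. Shift it to the line
$e^{\im u}=\sqrt{\alpha_-/\alpha_+}\,e^{\im x}$, $0\le x\le2\pi$. This is allowed,
because $q,\bar q=\OO(a)$ during the shift while $\Re z=1/2$. On the new line
\[
q=a\varsigma^2,\qquad\varsigma=\kappa^{1/2}\sin(x/2),\qquad
e^{-\im\ell}d\ell=w(x)\,dx,
\]
where $w=e^{-\im(u-\ecc\sin u)}(1-\ecc\cos u)$. At $x=\pi$ we have $\cos u=-1/\ecc$,
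so $w(\pi)\ne0$. Now put $z=\sqrt a\,\zeta$. The inner integral of $\sM$ becomes
\[
\sqrt a\int e^{\la\zeta^2}\Bigl(1-\frac{\varsigma^2}{\zeta^2}\Bigr)^{-1/2}
\mathsf B(\zeta)\,\frac{d\zeta}\im,\qquad
\mathsf B(\zeta)=e^{-\sqrt2\zeta^3/3}
\Bigl(1-\frac{\bar q}{(2-\sqrt a\zeta)^2}\Bigr)^{-1/2}.
\]
Assume that $\Re\kappa^{1/2}>0$; the estimates in the remaining case follow by
continuity. In the strip $0<\Re z\le1/2$ the integrand is holomorphic off the
segment $[0,\varsigma]$. We deform the contour into the imaginary axis and a loop
around this segment. Omitting the factor $\sqrt a$, the imaginary axis contributes
at most
\[
C\int_\RR e^{-\la v^2}\,|v|\,\bigl|v^2-|\varsigma|^2\bigr|^{-1/2}dv\le C\la^{-1/2}.
\]
With $\zeta=\varsigma\cos\vartheta$, the loop contributes
\[
\int_{-\pi/2}^{\pi/2}e^{\la\varsigma^2\cos^2\vartheta}\,\varsigma\cos\vartheta\;
\mathsf B(\varsigma\cos\vartheta)\,d\vartheta .
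\]
Consequently,
\begin{equation}\label{eq:M}
\frac{\sM}{\sqrt a}=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{-\pi/2}^{\pi/2}
e^{\la\kappa\,\mathsf p}\,\sA\,d\vartheta\,dx+\OO(\la^{-1/2}),\qquad
\mathsf p=\sin^2\frac x2\,\cos^2\vartheta .
\end{equation}
The amplitude $\sA=w\,\varsigma\cos\vartheta\,\mathsf B(\varsigma\cos\vartheta)$ is
uniformly bounded with all its derivatives in $(x,\vartheta)$, and
\[
\sA(\pi,0)=w(\pi)\,\kappa^{1/2}e^{-\sqrt2\kappa^{3/2}/3}+\OO(a).
\]

\smallskip
\emph{Step 4: the saddle point.} If $\Re\kappa\le0$, then \eqref{eq:M} gives
$\sM=\OO(\sqrt a)$. In this case $E\le\la^{-3/2}$, and \eqref{eq:first} follows from
Step 2.

Let $\Re\kappa\ge0$. Split $\sA$ smoothly into two parts, supported in
$\{\mathsf p\le1/4\}$ and $\{\mathsf p\ge1/8\}$. The first part contributes
$\OO(e^{\la\Re\kappa/4})$. The function $\mathsf p$ vanishes on the boundary of the
rectangle. Its only critical point with $\mathsf p>0$ is the nondegenerate maximum
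at $(\pi,0)$, where $\mathsf p\approx1-(x-\pi)^2/4-\vartheta^2$. By the Morse lemma
in dimension two, the push-forward under $\mathsf p$ of the second part of
$\sA\,d\vartheta\,dx$ has a density $m$ which is uniformly smooth on $[0,1]$. It
vanishes near $0$, and $m(1)=2\pi\sA(\pi,0)$. Integrating
$\int_0^1e^{\la\kappa\mathsf p}m(\mathsf p)\,d\mathsf p$ by parts twice, we get
\[
\frac{\sM}{\sqrt a}=\frac{\sA(\pi,0)}{\la\kappa}\,e^{\la\kappa}
+\OO\bigl(\la^{-2}e^{\la\Re\kappa}+e^{\la\Re\kappa/4}\bigr).
\]
After division by $\sqrt\la$, the error is $\OO(E/\la+\la^{-1/8}E^{1/4})=o(1+E)$.
This proves \eqref{eq:first} with $c_2=w(\pi)$.
\end{proof}

\subsection{The inner belt (Proposition \ref{prop:nondeg}, item 1)}

\emph{Secular orbits.} Expand \eqref{eq:W} to second order in $(q,\bar q)$. The terms
$q^2z^{-4}$ and $\bar q^2(2-z)^{-4}$ have zero integral in $\tau$. The remaining
quadratic term is $|q|^2/(4(1+\tau^2)^2)$, and the $\ell$-average of $|q|^2$ is
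$a^2(1+\frac32\ecc^2)$. Hence
\[
\ol F=-\frac{\sqrt2\,\pi}8\,a^2\Bigl(1+\frac32\ecc^2\Bigr)+\OO(a^3),
\]
in the $C^1$ norm with respect to $(\ecc,g)\in[\delta/2,1-\delta/2]\times\TT$. For
small $a$, the level curves which meet $3\delta/4\le\ecc\le1-3\delta/4$ are
therefore analytic graphs over $g$, along which $\ecc$ varies by $\OO(a)$. Their
action $J$ is a monotone function of the level, and $\ecc=\ecc_p+\OO(a)$. Writing
these curves as $G=G(g,L,J)$, the generating function
$L\ell+\int_0^gG(g',L,J)\,dg'$ gives the action-angle coordinates over $\II_\delta$.

\smallskip
\emph{Ellipticity.} Let $\hat F_m(I)$, $m\in\ZZ^2$, be the Fourier coefficients of
$F$ with respect to $\varphi$. Then
\begin{equation}\label{eq:Dfourier}
D=\sum_{m\in\ZZ^2}|\hat F_m|^2\,mm^{T},\qquad
F_1\,e^{-\im\chi}=\sum_{j\in\ZZ}\hat F_{(1,j)}\,e^{\im j\psi}.
\end{equation}
Each secular orbit passes through $g=0$ and $g=\pi$ with the same value of $a$. By
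\eqref{eq:first}, $|\sF|\le C$ at $g=0$, whereas
$|\sF|\ge c\la^{-3/2}e^{\delta\la}$ at $g=\pi$. So, for small $a$, $|F_1|$ is not
constant along the orbit. Thus at least two of the coefficients $\hat F_{(1,j)}$ are
nonzero. Their indices are linearly independent, and so $D$ is positive definite.

\smallskip
\emph{Type.} We claim that $|\sF|+|\pa_g\sF|\ge c>0$ for real $g$ and small $a$. If
$E\le c_0$, with $c_0$ a small constant, the first term of \eqref{eq:first}
dominates and the claim holds. If $E\ge c_0$, then $\Re\kappa>0$. On the disc of
radius $1/\la$ around $g$, the function $\kappa^{1/2}$ is holomorphic and $E$ changes
by a bounded factor. Cauchy's estimate for the remainder in \eqref{eq:first} gives
\[
\la^{-1}\pa_g\sF=\im\,c_2\,\kappa^{1/2}e^{-\sqrt2\kappa^{3/2}/3}
\la^{-3/2}e^{\la\kappa}+o(1+E),
\]
and the claim follows again.

Hence $|F_1|+|\pa_gF_1|\ge c\sqrt{a\la}\,e^{-2\nn/3}$. By \eqref{eq:higher},
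\[
\pa_\ell^2F=-2\Re(F_1e^{\im\ell})+\OO(e^{-11\nn/12}),
\]
and this formula can be differentiated once in $\ell$ and once in $g$. As
$11/12>2/3$, the four functions $\pa_\ell^2F$, $\pa_\ell^3F$, $\pa_g\pa_\ell^2F$ and
$\pa_g\pa_\ell^3F$ have no common zero. So $F$ is of type $2$.\qed

\subsection{The whole belt (Proposition \ref{prop:nondeg}, item 2)}

The function $\pa_\ell^2F$ is analytic on the connected set $\TT\times\YY$, and we
have just seen that it is not identically zero. It thus vanishes to finite order at
each point, and this order is bounded on compact sets.

Suppose that $\det D\equiv0$ in some action-angle domain $\WW$. Any two coefficients
$\hat F_m$ which are not identically zero are both nonzero at some point, by
analyticity. So, by \eqref{eq:Dfourier}, all such indices $m$ lie on one line. Hence
there is $m_*\ne0$ such that $\{m_*\cdot I,F\}=0$ on $\TT\times\WW$.

For $\ell\in\TT$, define an analytic vector field $\mathsf X_\ell$ on $\YY$ by
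$\mathsf X_\ell u=\{u,F\}(\ell,\cdot)$. The average $\ol{\mathsf X}$ of these fields
generates the secular flow. Let $\mathfrak g$ be the Lie algebra generated by
$\ol{\mathsf X}$ and all the $\mathsf X_\ell$, and let
$\mathfrak g(y)\subset T_y\YY$ be its evaluation at $y$. All these fields annihilate
$m_*\cdot I$ on $\WW$. Therefore $\dim\mathfrak g(y)\le2$ on $\WW$, and by
analyticity on all of $\YY$.

Now take $y$ in the inner belt, and let $I$ denote the actions there. Since the
fields are analytic, the flow of $\ol{\mathsf X}\in\mathfrak g$ preserves the
distribution $\mathfrak g(\cdot)$ \cite{Nag66}. It also preserves $I$. So the
subspace $dI(\mathfrak g(y))\subset\RR^2$ is constant along the secular orbit of $y$.
It contains the vectors $dI(\mathsf X_\ell)=-\pa_\varphi F$ at all points of the
corresponding torus, and these span $\RR^2$ because $D$ is positive definite.
Finally, $\ol{\mathsf X}(y)$ is a nonzero vector in the kernel of $dI$. Hence
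$\dim\mathfrak g(y)=3$, a contradiction.

This completes the proof of Proposition \ref{prop:nondeg}, and with it the proofs of
Theorems \ref{thm:inner}, \ref{thm:belt} and \ref{thm:full}.\qed

\end{document}
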